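\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem*{theoremprime}{Theorem 1$'$}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\title{On the number of distinct distances on high-dimensional spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the exponent in the Erd\H os distinct distances problem on spheres of all sufficiently large dimensions. There is an absolute constant $d_0$ such that, for $d\geq d_0$, any $N$ points on $\Sp^d$ determine at least
$$N^{\frac{2}{d-1}-o(1)}$$
distinct distances. Integer points on a sphere show that the exponent cannot be increased. It is larger than the exponent $2/d$ of $\R^d$, so in high dimensions, unlike dimension two, curvature changes the answer.

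The proof finds directions which behave, for a hypothetical counterexample, like the coordinate axes of the integer lattice. An incidence inequality and a pigeonhole argument improve these directions in turn, until their error is arbitrarily small.
\end{abstract}

\maketitle

\section{Introduction}
Guth and Katz \cite{GK} proved that $N$ points in the plane determine $\Omega(N/\log N)$ distinct distances. Tao \cite{Ta} observed that the bound persists on the sphere $\Sp^2$ and in the hyperbolic plane. Rudnev and Selig \cite{RS} gave a short proof of this by writing the relevant lines directly in Pl\"ucker coordinates, and they pointed to higher dimensions as the next target.

The Euclidean problem in higher dimensions has now been solved. Improving on Solymosi and Vu \cite{SV}, Tidor, Yu and Zakharov \cite{TYZ} obtained $N^{2/3-o(1)}$ distances in $\R^3$. The preprint \cite{OA} obtains $\Omega_d(N^{2/d})$ in $\R^d$ for every $d\geq3$, which matches the integer grid.

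On the sphere the natural example is different, see \cite{EFPR} and the survey \cite{Sh}. There are $\Omega_d(M^{(d+1)/2})$ points $x\in\mathbb Z^{d+1}$ with $0<|x|^2\leq M$, so one of the $M$ spheres carrying them has $\Omega_d(M^{(d-1)/2})$ points. Their squared distances are integers not exceeding $4M$. Writing $\Delta(P)$ for the set of distances in $P$, zero included, we get sets $P\subset\Sp^d$ of $N$ points with
\begin{equation}\label{example}
|\Delta(P)|=O_d\big(N^{\frac2{d-1}}\big).
\end{equation}
In large dimensions, the best lower bound we know of in the literature is $\Omega_d(N^{2/(d+1)})$, obtained by applying \cite{OA} in $\R^{d+1}$. Transferring the Euclidean theorem to $\Sp^d$, as was done for $d=2$, would only give the exponent $2/d$. An argument reaching \eqref{example} has to fail in $\R^d$, although $\R^d$ is a limit of large spheres.

\medskip
We show that the exponent in \eqref{example} is the right one for large $d$. Put $t=|\Delta(P)|$ and $D=d+1$. In the example, each coordinate takes about $t^{1/2}$ values. The ambient box thus has $t^{D/2}$ points, and the equation of the sphere costs a factor $t$. A general set comes with no preferred coordinates, and most of our work goes into finding a bounded number of them.

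Suppose we have orthonormal directions in which $P$ has additively structured projections of size $t^{1/2+\eps}$. We show that $|P|\leq t^{(D-2)/2+O(\eps)}$, with a further gain unless the set of dot products has strong additive structure. A counterexample cannot afford this gain. Its additive structure then lets us find new directions with $\eps/2$ in place of $\eps$, and we repeat. An incidence lemma for points and hyperplanes drives the inequality and also starts the iteration.

\medskip
The symbols $\ll$, $\gg$, $O$, $\Omega$ hide absolute constants unless they carry subscripts. A flat is an affine subspace. For $A\subset\R$ we write $kA=A+\dots+A$, with $k$ terms. The orthogonal projection of a vector $p$ on a subspace $V$ is denoted by $p_V$.

\section{Main results}

\begin{theorem}\label{main}
There is an absolute constant $d_0$ with the following property. For every $d\geq d_0$ and $\gamma>0$, every set $P$ of $N$ points on $\Sp^d$ satisfies
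$$|\Delta(P)|\gg_{d,\gamma} N^{\frac{2}{d-1}-\gamma}.$$
\end{theorem}

Together with \eqref{example}, this can be restated as follows.

\begin{theoremprime}
For fixed $d\geq d_0$ and $t\to\infty$, the largest subset of $\Sp^d$ with at most $t$ distances has $t^{\frac{d-1}{2}+o(1)}$ points.
\end{theoremprime}

For comparison, the classical bound of Delsarte, Goethals and Seidel \cite{DGS} is $O_d(t^d)$, and \cite{OA} gives $O_d(t^{(d+1)/2})$.

The constant $d_0$ is large and we have not computed it. The proof gives no rate for the $o(1)$ term. It does not cover small dimensions, such as $\Sp^3$, or hyperbolic space.

\medskip
We use none of the distance theorems quoted above. The combinatorial input consists of the following four facts. The first three can be found in \cite{TV}, and the last is due to Solymosi \cite{So}.

\begin{theorem}\label{tools}
Let $A,Z\subset\R$ be finite and nonempty, and let $K\geq2$.

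(i) (Balog--Szemer\'edi--Gowers.) If $a_1+a_2=a_3+a_4$ has at least $|A|^3/K$ solutions in $A$, then some $A'\subset A$ has $|A'|\geq K^{-O(1)}|A|$ and $|2A'|\leq K^{O(1)}|A'|$.

(ii) (Pl\"unnecke--Ruzsa.) If $|2A|\leq K|A|$, then $|kA-kA|\leq K^{2k}|A|$.

(iii) (Ruzsa.) If $|A+Z|\leq K|Z|$, then $A$ is covered by at most $K$ translates of $Z-Z$.

(iv) If $A$ consists of positive numbers, then $a_1a_2=a_3a_4$ has $O(|2A|^2\log(2|A|))$ solutions in $A$.
\end{theorem}

\section{Incidences with hyperplanes and spheres}

\subsection{Background}
To avoid repeated pigeonholing we use Hrushovski's coarse dimension \cite{Hr}. An account aimed at combinatorial applications is in \cite[Section 2.1]{BB}.

Take a non-principal ultrapower, indexed by $\mathbb N$, of the set-theoretic structure $(V_{\omega+\omega},\in)$ equipped with a well-ordering. First-order statements about reals, finite sets and maps, such as Theorem \ref{tools}, remain true in it. From now on these objects are understood in the ultrapower, while dimensions and exponents are standard. Exponents that enter definitions are taken to be rational; our inequalities always leave room for this.

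Fix an infinite integer $t$. For a finite set $X$, let $\delta(X)$ be the standard part of $\log|X|/\log t$. A {\em base} is a countable set $C$ of elements of the ultrapower, containing $t$. Put
$$H(x\mid C)=\inf\{\delta(X):\ x\in X,\ X\mbox{ finite and definable over }C\}.$$
This will be finite whenever we use it. One may think of it as conditional entropy in units of $\log t$. Note that $x$ may itself be a set, in which case $H(x\mid C)$ measures the number of choices for the set, and $\delta(x)$ its size.

The quantity $H(x\mid C)$ does not increase when $C$ grows, and it vanishes if $x$ is definable over $C$. It obeys the chain rule
$$H(x,y\mid C)=H(x\mid C)+H(y\mid C,x).$$
We call $x$ and $y$ {\em independent} over $C$ if $H(x\mid C,y)=H(x\mid C)$.

A {\em copy} of $x$ over $C$ is an element satisfying the same formulas with parameters in $C$. There is always a copy that is independent over $C$ of all the objects introduced so far, and we call it a {\em fresh} copy. Every nonempty finite set $X$ definable over $C$ contains an $x$ with $H(x\mid C)=\delta(X)$. Thanks to the well-ordering, choices can be made definably from the data on which they depend.

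Finally, let $(X_v)$ be a family of sets definable over $C$, with $\sum_v|X_v|^k\leq t^{s}$. If $y\in X_v$, then taking $k$ fresh copies of $y$ over $C,v$ gives
\begin{equation}\label{moment}
H(v\mid C)+kH(y\mid C,v)\leq s.
\end{equation}

\subsection{Cells and rich hyperplanes}
The first lemma is a form of the usual cell decomposition by random sampling, cf.\ \cite{CS}.

\begin{lemma}\label{cells}
Let $x,y\in\R^D$ be independent over $C$. Let $\Sigma\subset\R$ be definable over $C,y$, with $\delta(\Sigma)<\infty$, and let $m\geq0$, $\eta>0$. There is a map $f$ on $\R^D$, definable over $C$, with the following properties.

(i) $\delta(f(F))\leq km$ for every $k$-dimensional flat $F$.

(ii) Let $x'$ be a fresh copy of $x$ over $C,y,f(x)$. Then $y$ is independent of $(x,x')$ over $C$, and the closed interval $J$ with endpoints $x\cdot y$, $x'\cdot y$ satisfies
$$\delta(\Sigma\cap J)\leq\max(0,\delta(\Sigma)-m)+\eta.$$
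\end{lemma}

\begin{proof}
Write $\Sigma=\Sigma_y$ and $\sigma=\delta(\Sigma)$. Choose sets $X\ni x$ and $Y\ni y$, definable over $C$, with $\delta(X)<\infty$, $\delta(Y)\leq H(y\mid C)+\eta/4$, and $|\Sigma_{y'}|\leq t^{\sigma+\eta/4}$ for all $y'\in Y$.

Consider the affine functions $z\mapsto z\cdot y'-w$, indexed by $y'\in Y$, $w\in\Sigma_{y'}$. Say that a function separates two points if its signs at them differ, zero being counted as a sign. By the union bound, there is a sample of $O(t^m\log(2|X|))$ functions which separates every pair in $X$ that is separated by more than a fraction $t^{-m}$ of the family. Let $f$ be the vector of signs of the sample. Since $s$ affine functions have $O_k(s^k)$ sign vectors on a $k$-flat, (i) holds.

We have
$$H(x,x'\mid C,y)=H(x\mid C)+H(x\mid C,f(x))\geq H(x,x'\mid C),$$
which is the asserted independence. As $f(x)=f(x')$, at most $|Y|t^{\sigma-m+\eta/4}$ functions separate $x$ and $x'$. So at most $|Y|t^{-3\eta/4}$ elements $y'$ contribute more than $t^{\sigma-m+\eta}$ of these functions. The point $y$ is not among them, because $H(y\mid C,x,x')=H(y\mid C)$. If $J$ is not a single point, then each $w\in\Sigma\cap J$ gives a separating function, and (ii) follows.
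\end{proof}

The next lemma is related to the bound of Elekes and T\'oth \cite{ET} for rich hyperplanes. Its proof imitates the definition of successive minima, which lets us allow the points on a hyperplane to lie in a smaller flat.

\begin{lemma}\label{inc}
Let $x,y\in\R^D$ be independent over $C$, and put $r=H(x\cdot y\mid C,y)$. Let $x$ lie in a flat definable over $C$ and parallel to a subspace $E$. Suppose that, for some $\nu>0$,
\begin{equation}\label{sep}
H(y\mid C,v)\leq H(y\mid C)-\nu\quad\mbox{ for all nonzero }v\in E\mbox{ with }v\cdot y=0.
\end{equation}
Then for every $\eta>0$ there are copies $x_1,\dots,x_k$ of $x$ over $C$ and numbers $r\geq m_1\geq\dots\geq m_k\geq0$ such that the vectors $v_i=x_i-x$ are linearly independent and orthogonal to $y$, and
\begin{align}
H(x\mid C)&\leq r+m_1+\dots+m_k+\eta,\label{inc1}\\
H(y\mid C)-H(y\mid C,x,v_1,\dots,v_i)&\leq (r-m_1)+\dots+(r-m_i)+\eta\qquad(i\leq k).\label{inc2}
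\end{align}
In particular, with $\boldsymbol v=(v_1,\dots,v_k)$ and $I=H(y\mid C)-H(y\mid C,x,\boldsymbol v)$,
\begin{equation}\label{inc3}
H(x\mid C)+I\leq(k+1)r+2\eta.
\end{equation}
\end{lemma}

\begin{proof}
Put $\tau=x\cdot y$. Let $L$ be a large integer, let $\mu=r/L$, and let $\eta'>0$ be much smaller than $\min(\eta,\nu)/(DL)$.

We first construct cells $c_1,\dots,c_L$, which are functions of $x$. Write
$$C_\lambda=(C,c_1,\dots,c_\lambda),\qquad r_\lambda=H(\tau\mid C_\lambda,y).$$
Given $C_\lambda$, take a set $\Sigma\ni\tau$ definable over $C_\lambda,y$ with $\delta(\Sigma)\leq r_\lambda+\eta'$. Apply Lemma \ref{cells} over $C_\lambda$ with $m=\mu$ and error $\eta'$, and put $c_{\lambda+1}=f(x)$. For the copy $x'$ in that lemma, $r_{\lambda+1}=H(x'\cdot y\mid C_{\lambda+1},y,\tau)$. The value $x'\cdot y$ is close to $\tau$ in the ordered set $\Sigma$, so $r_{\lambda+1}\leq\max(0,r_\lambda+\eta'-\mu)+\eta'$. Hence
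$$r_\lambda\leq r-\lambda\mu+2L\eta'.$$

Put $B_\lambda=(C_\lambda,y,\tau)$, and run through $\lambda=L,L-1,\dots,0$. At level $\lambda$, look for a copy $x'$ of $x$ over $B_\lambda$ such that
\begin{itemize}
\item $x'$ is independent over $B_\lambda$ of $x$ and the points already chosen, and
\item $x'-x$ is outside the span of the vectors already chosen.
\end{itemize}
If there is one, make it the next $x_i$, put $m_i=\lambda\mu$, and look again. Otherwise pass to the next level. Let $k_\lambda$ be the number of points chosen at levels $\geq\lambda$.

If $x_i$ is chosen at level $\lambda$, then by the chain rule
\begin{align*}
H(y\mid C,x,x_{<i})-H(y\mid C,x,x_{\leq i})&=H(x_i\mid C,x,x_{<i})-H(x_i\mid C,y,x,x_{<i})\\
&\leq H(x\mid C_\lambda)-H(x\mid B_\lambda)=r_\lambda.
\end{align*}
Summing gives \eqref{inc2}. Since $r_L<\nu$, it also follows from \eqref{sep} that $k_L=0$. So a fresh copy of $x$ over $B_L$ equals $x$, that is, $H(x\mid B_L)=0$.

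At the end of a level $\lambda<L$, a fresh copy of $x$ over $B_\lambda$ lies in the flat $x+{\rm span}(v_1,\dots,v_{k_\lambda})$, and is independent of this flat over $B_\lambda$. Lemma \ref{cells}(i) therefore gives $H(c_{\lambda+1}\mid B_\lambda)\leq k_\lambda\mu$. Thus
$$H(x\mid C)=r+H(x\mid B_0)\leq r+\sum_{\lambda<L}k_\lambda\mu=r+\sum_{i\le k}(m_i+\mu).$$
This is \eqref{inc1} once $D\mu\leq\eta$.
\end{proof}

\subsection{Spheres in a Cartesian product}
The equation of the sphere enters through the following lemma. Let $A_i,A_i'\subset\R$, $1\leq i\leq12$, be sets symmetric about $0$, with $|4A_i|,|4A_i'|\leq s$ and $s\geq 2$. Let $S,S'$ be the intersections of $\prod A_i$ with two spheres centred at the origin of $\R^{12}$. We show in the Appendix that
\begin{align}
\sum_{v}\big|\{(x,x')\in S\times S':\ x-x'=v\}\big|^2&\ll s^{28}\log^4s,\label{count1}\\
\sum_{v\in\prod 2A_i}\Big|\Big\{y\in\prod A_i':\ v\cdot y=0\Big\}\Big|^6&\ll s^{72}\log^6s.\label{count2}
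\end{align}

\begin{lemma}\label{block}
Suppose that these sets are definable over $C$, and that $\delta(4A_i),\delta(4A_i')\leq\frac12+\eps$. Let $x\in S$ and $h=H(x\mid C)$.

(i) If $x'\in S'$ is independent of $x$ over $C$ and $H(x'\mid C)=h$, then $H(x-x'\mid C)\geq4h-14-O(\eps)$. Moreover, $h\leq5+O(\eps)$.

(ii) If $y\in\prod A_i'$ is independent of $x$ over $C$, then
$$H(x\mid C,y,x\cdot y)+H(y\mid C)\leq 10-\frac{5-h}3+O(\eps).$$
\end{lemma}

\begin{proof}
We omit $C$ from the notation. For any $x'\in S'$ and $v=x-x'$, estimates \eqref{moment} and \eqref{count1} give
\begin{equation}\label{en}
H(v)+2H(x\mid v)\leq14+O(\eps).
\end{equation}
In case (i) we have $H(x\mid v)=2h-H(v)$, whence the first claim. For the second, let $x'$ be a fresh copy of $x$ and use $H(v)\leq6+12\eps$.

For (ii), take $S'=S$ and let $x'$ be a fresh copy of $x$ over $y,x\cdot y$. Then $v\cdot y=0$, so \eqref{count2} gives $H(v)+6H(y\mid v)\leq36+O(\eps)$. Also $H(v)+H(x\mid v)\leq2h$. Add \eqref{en} and these two inequalities with weights $\frac16,\frac16,\frac23$. We obtain
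\begin{align*}
h+H(y)+H(x\mid y,x\cdot y)=H(x,x',y)&\leq H(v)+H(x\mid v)+H(y\mid v)\\
&\leq\tfrac{25}3+\tfrac43h+O(\eps).\qedhere
\end{align*}
\end{proof}

\section{Proof of Theorem \ref{main}}
Choose a large absolute constant $l$, then an integer $j$ that is large in terms of $l$, and put $\theta=1/(10j)$. Implied constants in this section do not depend on $l$, $j$ or the dimension.

\subsection{Reduction to a well-spread set}
If a spherical set lies in a $k$-flat and has at most $t$ distances, then it has at most $t^{k+1}$ points, since each point is determined by its distances to an affine basis chosen from the set. So if the theorem fails for $d$, it fails along a sequence of sets whose numbers of distances tend to infinity. In the ultrapower we get $P\subset\Sp^d$ with $t=|\Delta(P)|$ infinite and $\delta(P)>(d-1)/2$.

Choose a flat $F$ maximising $|P\cap F|\,t^{-(1/2-\theta)\dim F}$. Put $D=\dim F$ and $a=\delta(P\cap F)$. Comparison with $\R^{d+1}$ gives
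$$D+1\geq a>\frac{D-2}2+\theta(d+1-D)\geq\theta(d+1)-1.$$
We take $d_0$ so large that this forces $D\geq j^3$. Replace $P$ by $P\cap F$ and apply a similarity. Now $P$ lies on the unit sphere of $\R^D$, the set $T=\{p\cdot q:\ p,q\in P\}$ has at most $t$ elements, and
\begin{equation}\label{big}
a=\delta(P)>\frac{D-2}2.
\end{equation}
By maximality, every flat $F'\subset\R^D$ of codimension $k$ satisfies
\begin{equation}\label{spread}
\delta(P\cap F')\leq a-k\big(\tfrac12-\theta\big).
\end{equation}
We shall derive a contradiction. All bases will contain $P$. A point $p\in P$ is {\em generic} over $C$ if $H(p\mid C)=a$.

Let $p$ be generic over $C$. An {\em $\eps$-frame} for $p$ over $C$ is an orthonormal system $u_1,\dots,u_l$, definable over $C$, for which there are symmetric sets $A_1,\dots,A_l\subset\R$, definable over $C,p$, with
\begin{equation}\label{frame}
u_i\cdot p\in A_i,\qquad\delta(4A_i)\leq\tfrac12+\eps,\qquad H(A_i\mid C)\leq\eps.
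\end{equation}
In particular, $H(u_i\cdot p\mid C)\leq\frac12+2\eps$. The system remains an $\eps$-frame if we pass to a copy of $p$ over $C$, or to a larger base over which $p$ is generic.

Let $\R^D=V\oplus W$ be an orthogonal decomposition definable over $C$, and let $p,q\in P$ be independent over $C$. Put
\begin{align*}
g_V&=1-H(p_V\cdot q_V\mid C,p_W,q_V)=1-H(p\cdot q\mid C,p_W,q),\\
g_W&=1-H(p_W\cdot q_W\mid C,p_W,q_V)=1-H(p\cdot q\mid C,p,q_V).
\end{align*}
Both numbers lie in $[0,1]$. They measure how much of $T$ is missed when $p$ moves parallel to $V$, and when $q$ moves parallel to $W$.

\subsection{The main inequality}
Given a frame, put
$$U={\rm span}(u_1,\dots,u_{12}),\quad U'={\rm span}(u_{13},\dots,u_{24}),\quad W={\rm span}(u_{13},\dots,u_l),\quad V=W^\perp.$$
Thus $U\subset V$ and $U'\subset W$.

\begin{proposition}\label{ineq}
Let $p,q$ be generic and independent over $C$, with a common $\eps$-frame, where $\eps\leq1/(100l)$. Put $h=H(p_U\mid C,p_{U^\perp})$. Then $h\leq5+O(\eps)$ and
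\begin{equation}\label{key}
2a+l\,g_V+\frac l4\,g_W+\frac{5-h}3\leq D-2+O(\eps).
\end{equation}
\end{proposition}

\begin{proof}
We omit $C$ from the notation and estimate the two brackets in
\begin{equation}\label{split}
2a=\big[H(p\mid p_W)+H(q_V)\big]+\big[H(q\mid q_V)+H(p_W)\big].
\end{equation}

\medskip
{\em The block $U$.} Given $p_{U^\perp}$, the vector $p_U$ lies on a fixed sphere. Add $p_{U^\perp}$ to the base, along with the sets $A_1,\dots,A_{12}$ belonging to $p$ and those belonging to $q$. The sets change the quantities below by $O(\eps)$, and $p,q$ stay independent. Lemma \ref{block} gives $h\leq5+O(\eps)$ and
\begin{equation}\label{Lambda}
\Lambda:=H(p_U\mid p_{U^\perp},q_U,p_U\cdot q_U)+H(q_U)\leq10-\frac{5-h}3+O(\eps).
\end{equation}

\medskip
{\em The first bracket.} Put
$$B=(p_W,q_U),\qquad E=(V\cap U^\perp)+\R q_U,\qquad x=p_W+p_E.$$
Since $q_V\in E$, we have $x\cdot q=p\cdot q=:\tau$. Knowing $(B,x)$ is the same as knowing $(p_{U^\perp},q_U,p_U\cdot q_U)$. Therefore
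\begin{equation}\label{first}
H(p\mid p_W)+H(q_V)=\Lambda+H(x\mid B)+H(q_V\mid B).
\end{equation}

Apply Lemma \ref{inc} to $x,q$ over $B$, with $r=1-g_V$. To check \eqref{sep}, note that a nonzero $v\in E$ orthogonal to $q$ is not in $U$. So $H(q\mid B,v)\leq a-13(\frac12-\theta)$ by \eqref{spread}, whereas $H(q\mid B)\geq a-6-24\eps$.

For the same reason, the resulting vectors $v_1,\dots,v_k$ are independent modulo $U$. We need $n=\dim V-12-k$ more vectors to span $V$ together with them and $U$. Now
$$H(p\mid p_W)\geq a-(l-12)\big(\tfrac12+2\eps\big)>a-(l-11)\big(\tfrac12-\theta\big).$$
By \eqref{spread}, the points of $P$ in the flat $p_W+V$ affinely span it. So we can take the missing vectors to be $p_i-x$, $1\leq i\leq n$, with $p_i\in P$ definable over $B,x,\boldsymbol v$.

Given $B,x,\boldsymbol v$, the values $\tau,p_1\cdot q,\dots,p_n\cdot q\in T$ determine $q_V$. They then also determine $p_W\cdot q_W=\tau-p_E\cdot q_V$. Hence
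$$H(q\mid B,x,\boldsymbol v)\leq1+n+H(q\mid p_W,q_V,p_W\cdot q_W)=n+g_W+H(q\mid q_V).$$
With $I$ as in Lemma \ref{inc}, this says that $H(q_V\mid B)\leq I+n+g_W$. By \eqref{inc3},
$$H(x\mid B)+H(q_V\mid B)\leq(k+1)(1-g_V)+n+g_W+2\eta.$$
Also $H(x\mid B)\geq H(p\mid p_W)-H(p_U)\geq a-l-7$, so $k+1\geq l$ by \eqref{inc3}. Substitute into \eqref{first} and let $\eta\to0$:
\begin{equation}\label{br1}
H(p\mid p_W)+H(q_V)\leq\Lambda+\dim V-11-l\,g_V+g_W.
\end{equation}

\medskip
{\em The second bracket.} Repeat the argument with $(q,p,U',W,V)$ in place of $(p,q,U,V,W)$. The analogue $\Lambda'$ of $\Lambda$ is at most $10+O(\eps)$. Lemma \ref{inc} now has $r=1-g_W$, and yields $k'$ vectors and a number $I'$.

This time, take the missing $n'=l-24-k'$ vectors from among $u_{25},\dots,u_l$. Each has $H(u_i\cdot p)\leq\frac23$, so $H(p_W\mid q_V,p_{U'})\leq I'+\frac23n'$. Both $1-g_W$ and $\frac23$ are at most $1-g_W/3$. Therefore
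\begin{equation}\label{br2}
H(q\mid q_V)+H(p_W)\leq\Lambda'+(l-23)\Big(1-\frac{g_W}3\Big).
\end{equation}
Add \eqref{br1} and \eqref{br2}, and use \eqref{split}, \eqref{Lambda} and $\dim V=D-l+12$. This gives \eqref{key} for $l\geq104$.
\end{proof}

\subsection{Constructing frames}
Small values of $g_V$ and $g_W$ force additive structure on $T$. We use it to find frames by the pigeonhole principle, as in Minkowski's theorem on short vectors.

\begin{proposition}\label{short}
Let $p^*$ be generic over $C_0$. Let $\R^D=V\oplus W$ be an orthogonal decomposition definable over $C_0$, with $n=\dim V\geq100l$. Let $\kappa,\xi>0$, with $\kappa+\xi/n$ less than a small absolute constant.

Suppose that the following holds for every base $C\supset C_0$ and all copies $p,q$ of $p^*$ over $C_0$ that are generic and independent over $C$.

(i) $g_V,g_W\leq\kappa$.

(ii) For every $z$ definable over $C,p$ there is a base $B\supset C\cup\{p_W,z\}$, with all its elements definable over $C,p$, such that any two copies $p_1,p_2$ of $p$ over $B$, independent over $B$, satisfy
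$$H(p_1-p_2\mid B)\geq\frac n2-\xi-4H(z\mid C).$$

Then some generic point has an $\eps$-frame over some base, with $\eps=O(\kappa+\xi/n)$.
\end{proposition}

\begin{proof}
Let $\eps$ be a sufficiently large absolute multiple of $\kappa+\xi/n$. Suppose that for some $i<l$ we have a base $C\supset C_0$, a copy $p$ of $p^*$ over $C_0$ that is generic over $C$, and orthonormal vectors $u_1,\dots,u_i\in V$, definable over $C$ and satisfying \eqref{frame}. We add one more vector. Let $q$ be a fresh copy of $p$ over $C$, and put $\tau=p\cdot q$.

\medskip
{\em Step 1: additive structure.} Remove from $T$, for as long as possible, disjoint subsets $T_1,T_2,\dots$ with
$$|T_b|\geq t^{1-K\kappa},\qquad|2T_b|\leq t^{1+K\kappa}.$$
There are at most $t^{K\kappa}$ of them. By Theorem \ref{tools}(i), if the absolute constant $K$ is large enough, the remainder $T_0$ has fewer than $t^{3-4\kappa}$ additive quadruples.

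We claim that $\tau\notin T_0$. Take a fresh copy $p'$ of $p$ over $C,p_W,q$, and then a fresh copy $q'$ of $q$ over $C,p,p',q_V$. As $p-p'\in V$ and $q-q'\in W$,
$$p\cdot q+p'\cdot q'=p'\cdot q+p\cdot q'.$$
All four terms are copies of $\tau$ over $C$. By (i), each of
$$H(\tau\mid C),\qquad H(p'\cdot q\mid C,p,q),\qquad H(p\cdot q'\mid C,p,p',q)$$
is at least $1-\kappa$. So the quadruple has $H\geq3-3\kappa$ over $C$, which proves the claim.

Let $\tau\in T_e$, so that $e\geq1$ and $H(e\mid C)\leq K\kappa$. Let $Y$ be the union of the sets $T_b$, $b\geq1$, that meet some translate of $T_e$ in at least $t^{1-(2K+2)\kappa}$ points. Apply Theorem \ref{tools}(iii) to $T_b$, with $Z$ this intersection. It follows that $Y$ is covered by $t^{O(\kappa)}$ translates of $T_e-T_e$. By Theorem \ref{tools}(ii), the set $G=Y-Y$ satisfies
\begin{equation}\label{G}
\delta(17G)\leq1+O(\kappa).
\end{equation}
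It is definable over $C,e$.

Now let $p_1$ be a copy of $p$ over $C,p_W,q$ such that $q$ is independent of $(p,p_1)$ over $C$. We claim that
\begin{equation}\label{inY}
p_1\cdot q\in Y.
\end{equation}
Indeed, $p_1\cdot q\in T_b$ for some $b\geq1$, and $\tau\in T_e\cap(T_b-w)$, where $w=(p_1-p)\cdot q_V$. This intersection is definable over $C,p,p_1,q_V,e,b$. Over that base, $\tau$ has $H\geq1-g_W-2K\kappa$. So the intersection is large enough to give $T_b\subset Y$.

\medskip
{\em Step 2: a short vector.} Apply (ii) to $z=(A_1,\dots,A_i)$, the sets belonging to $p$. Let $p_1,p_2$ be successive fresh copies of $p$ over $B,q$. Then $p,p_1,p_2$ are independent over $B$, and $q$ is generic over $C,p,p_1,p_2$. Put
$$x=p_1-p_2\in V,\qquad B'=(C,p,u_1\cdot x,\dots,u_i\cdot x).$$
By \eqref{inY}, $x\cdot q\in G$. Since $u_b\cdot x\in2A_b$ for $b\leq i$, hypothesis (ii) gives
$$H(x\mid B')\geq\frac n2-\xi-4i\eps-i\Big(\frac12+\eps\Big)\geq\frac{n-i}2-\xi-5l\eps.$$
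The point $x$ lies in a flat of dimension $n-i$, definable over $B'$. Apply Lemma \ref{cells} to $x,q$ over $B'$, with
$$\Sigma=17G,\qquad m=\frac12-\frac{\xi+6l\eps}{n-i}>0.$$
Then $H(x\mid B',f(x))\geq l\eps>0$. So a fresh copy $x'$ of $x$ over $B',q,f(x)$ differs from $x$. The vector $u=x-x'\in V$ is orthogonal to $u_1,\dots,u_i$, and $u\cdot q\in2G$. The point $q$ is generic over $C'=(C,p,x,x')$.

By \eqref{G}, our choice of $\eps$ and the inequality $n\geq100l$, the interval $J$ between $x\cdot q$ and $x'\cdot q$ contains at most $t^{1/2+\eps}$ elements of $17G$. The left endpoint of $J$ belongs to $G$. Hence
$$\big|16G\cap[0,|u\cdot q|]\big|\leq t^{1/2+\eps}.$$
Let $\rho$ be the largest element of $2G$ with $|16G\cap[0,\rho]|\leq t^{1/2+\eps}$, and put $A=2G\cap[-\rho,\rho]$. Then $A$ is symmetric and $u\cdot q\in A$.

Taking differences shows that an interval of length $\rho$ contains at most $t^{1/2+\eps}$ elements of $8G$. As $4A\subset8G\cap[-4\rho,4\rho]$, we get $\delta(4A)\leq\frac12+\eps$. Finally, $A$ is definable over $C,e$, so $H(A\mid C')\leq K\kappa\leq\eps$.

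Divide $u$ and $A$ by $|u|$ to obtain $u_{i+1}$ and $A_{i+1}$. The induction continues with $q,C'$ in place of $p,C$.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{main}}
Two lemmas remain: one to start the iteration, and one to continue it.

\begin{lemma}\label{start}
Some generic point has an $O(1/j)$-frame over some base.
\end{lemma}

\begin{proof}
In this proof Lemma \ref{inc} is always applied to a generic point $y$, so \eqref{sep} follows from \eqref{spread}.

Apply it first to two independent generic points $x,y$, with $\eta$ small. Since $r\leq1$, inequalities \eqref{inc1} and \eqref{big} give $m_1+\dots+m_k\geq D/2-3$. Thus $k\geq j$. As the $m_i$ decrease and $k\leq D$, we have $m_1+\dots+m_j\geq j(\frac12-\frac3D)$.

Put $W={\rm span}(v_1,\dots,v_j)$, $V=W^\perp$ and $n=D-j$. Since $y\in V$, \eqref{inc2} gives
\begin{equation}\label{rich}
\delta(P\cap V)\geq a-\frac j2-\frac1{10}.
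\end{equation}
By \eqref{spread}, the set $P\cap V$ spans $V$.

Let $C$ be any base containing $x,x_1,\dots,x_j$, and let $p$ be generic over $C$. The $j+1$ dot products of $p$ with these points lie in $T$ and determine $p_W$. So
\begin{equation}\label{sV}
H(p\mid C,p_W)\geq a-j-1\geq\frac n2-j.
\end{equation}

Next take $x'\in P\cap V$ with $H(x'\mid C,p)=\delta(P\cap V)$, and apply Lemma \ref{inc} to $x',p$. Keeping the notation $k,I,\boldsymbol v$ for its output, we have $\delta(P\cap V)+I\leq k+1+2\eta$. Given $\boldsymbol v$, the vector $p_V$ is determined by the dot products of $p$ with $n-k$ points of $P\cap V$. Hence $a-I\leq n-k+H(p\mid C,p_V)$. Together with \eqref{rich} and \eqref{big}, this yields
\begin{equation}\label{sW}
H(p\mid C,p_V)\geq a+\delta(P\cap V)-n-1-2\eta\geq\frac j2-4.
\end{equation}

Now let $p,q$ be generic and independent over $C$. Let $Z$ be $V$ or $W$, and put $s=H(p\mid C,p_{Z^\perp})$. Apply Lemma \ref{inc} to $p,q$ over $C,p_{Z^\perp}$. Here $k\leq\dim Z$, and $I\geq k(\frac12-\theta)$ by \eqref{spread}. So \eqref{inc3} gives, as $\eta\to0$,
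$$H(p\cdot q\mid C,p_{Z^\perp},q)\geq\frac12-\theta+\frac{s-1/2}{\dim Z+1}.$$
By \eqref{sV} and \eqref{sW}, the right-hand side is $1-O(1/j)$ in both cases. Using this with $Z=V$, and with $Z=W$ after exchanging $p$ and $q$, we get $g_V,g_W=O(1/j)$.

This is hypothesis (i) of Proposition \ref{short}. Hypothesis (ii) holds with $B=(C,p_W,z)$ and $\xi=j$, by \eqref{sV} and the inequality $H(p_1-p_2\mid B)\geq H(p\mid B)$. The proposition gives the required frame.
\end{proof}

\begin{lemma}\label{halve}
Let $0<\eps\leq1/(100l)$. If some generic point has an $\eps$-frame, then some generic point has an $(\eps/2)$-frame, possibly over another base.
\end{lemma}

\begin{proof}
Let $p^*$ have an $\eps$-frame over $C_0$, and let $U,V,W$ be the associated subspaces. Put $n=\dim V=D-l+12$. Let $C,p,q$ be as in Proposition \ref{short}. Comparing \eqref{key} with \eqref{big}, we find
$$g_V,g_W=O(\eps/l),\qquad H(p_U\mid C,p_{U^\perp})\geq5-O(\eps).$$
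In particular, hypothesis (i) holds with $\kappa=O(\eps/l)$.

For hypothesis (ii), take $B=(C,p_W,z,A_1,\dots,A_{12})$ and put $\zeta=H(z\mid C)$. By \eqref{frame} and \eqref{big},
$$H(p\mid B)\geq\frac n2-1-2l\eps-\zeta,\qquad h':=H(p_U\mid B,p_{U^\perp})\geq5-O(\eps)-\zeta.$$
Split $p_1-p_2$ into its components in $U^\perp$ and $U$, as in the fibring inequality of \cite{GGMT}, and apply Lemma \ref{block}(i) to the second component:
\begin{align*}
H(p_1-p_2\mid B)&\geq H(p_{U^\perp}\mid B)+H\big((p_1-p_2)_U\mid B,(p_1)_{U^\perp},(p_2)_{U^\perp}\big)\\
&\geq H(p\mid B)-h'+4h'-14-O(\eps)\\
&\geq\frac n2-O(l\eps)-4\zeta.
\end{align*}
So (ii) holds with $\xi=O(l\eps)$. Proposition \ref{short} gives an $\eps'$-frame with $\eps'=O(\eps/l+l\eps/n)$. Our choice of $l$ and $j$ makes this at most $\eps/2$.
\end{proof}

As $j$ is large in terms of $l$, Lemmas \ref{start} and \ref{halve} provide $\eps$-frames for arbitrarily small $\eps>0$. Apply Proposition \ref{ineq} to a point with such a frame and a fresh copy of it. We get $2a\leq D-2+O(\eps)$ for arbitrarily small $\eps$, contradicting \eqref{big}. Theorem \ref{main} follows. \qed

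\section*{Appendix. Derivation of \eqref{count1} and \eqref{count2}}
These are statements about ordinary finite sets, and we prove them by the circle method.

Let $B_1,\dots,B_4$ be any four of the sets $2A_i$, $2A_i'$. Each is symmetric and has $|2B_i|\leq s$. We claim that
\begin{equation}\label{mult}
\big|\{b_1b_2=b_3b_4:\ b_i\in B_i\}\big|\ll s^2\log s.
\end{equation}
There are $O(s^2)$ solutions in which both sides vanish. For the others, symmetry lets us assume that all $b_i$ are positive. By the Cauchy--Schwarz inequality, the count is then at most the geometric mean of the counts for the four sets taken separately. Theorem \ref{tools}(iv) gives \eqref{mult}.

Let $\Gamma$ be a finitely generated additive subgroup of $\R$ containing all the numbers that occur below. The variables $\chi,\alpha,\alpha_i$ range over its characters, and integrals are taken with respect to the Haar probability measure.

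\medskip
{\em Proof of \eqref{count1}.} Let $S$ have equation $|x|^2=R$. Its Fourier transform is
$$\widehat S(\alpha_1,\dots,\alpha_{12})=\int\chi(-R)\prod_{i=1}^{12}\phi_i(\chi,\alpha_i)\,d\chi,\qquad\phi_i(\chi,\alpha)=\sum_{x\in A_i}\chi(x^2)\alpha(x).$$
Put
$$\psi_i(\chi)=\int|\phi_i(\chi,\alpha)|^4\,d\alpha=\sum_{\substack{x_1+x_2=x_3+x_4\\ x_1,\dots,x_4\in A_i}}\chi\big(-2(x_1-x_3)(x_2-x_3)\big).$$
Then $0\leq\psi_i\leq s^3$. Fixing the two variables $x_3$ in $\int\psi_i^2$ and using \eqref{mult}, we get $\int\psi_i^2\ll s^4\log s$. The Minkowski and H\"older inequalities now give
$$\|\widehat S\|_4\leq\int\prod_{i=1}^{12}\psi_i^{1/4}\,d\chi\leq\prod_{i=1}^{12}\Big(\int\psi_i^3\,d\chi\Big)^{1/12}\ll s^7\log s.$$
The same holds for $S'$. The left-hand side of \eqref{count1} equals $\int|\widehat S|^2|\widehat{S'}|^2$, which is at most $\|\widehat S\|_4^2\|\widehat{S'}\|_4^2\ll s^{28}\log^4s$.

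\medskip
{\em Proof of \eqref{count2}.} Put $\omega_i(\chi,w)=\sum_{y\in A_i'}\chi(wy)$, so that $|\omega_i|\leq s$. The number $n(v)$ of points $y\in\prod A_i'$ orthogonal to $v$ equals $\int\prod_i\omega_i(\chi,v_i)\,d\chi$. Group the factors into six pairs. By H\"older's inequality,
$$n(v)^6\leq\prod_{i=1}^6\Big(s^8\int|\omega_i(\chi,v_i)\,\omega_{i+6}(\chi,v_{i+6})|^2\,d\chi\Big).$$
The sum of the $i$th integral over $v_i\in2A_i$ and $v_{i+6}\in2A_{i+6}$ counts the solutions of
$$v_i(y-y')=v_{i+6}(z-z'),\qquad y,y'\in A_i',\quad z,z'\in A_{i+6}'.$$
Fixing $y',z'$ and using \eqref{mult}, we bound their number by $O(s^4\log s)$. Hence $\sum_vn(v)^6\ll(s^{12}\log s)^6$, as required.

\end{document}
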